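# Finding a shortest odd hole in $O(n^{6.66})$ time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find a shortest odd hole of an $n$-vertex graph in $O(n^7)$ time using only breadth-first search, and in $O(n^{6.66})$ time using fast matrix multiplication. The best previous bound was $O(n^{13})$. The second algorithm also improves the $O(n^7)$ bounds for detecting an odd hole and for recognizing perfect graphs.

## 1. Introduction

A *hole* is an induced cycle of length at least four. Let $G=(V,E)$ have $n$ vertices, $m$ edges and no isolated vertices.

Chudnovsky, Scott, Seymour and Spirkl [2] showed how to detect an odd hole in $O(n^9)$ time, and Lai, Lu and Thorup [4] reduced this to $O(n^8)$. Chudnovsky, Scott and Seymour [1] gave the first polynomial algorithm for finding a *shortest* odd hole, running in $O(n^{14})$ time. The best bounds we know of are due to Chiu, Lai and Lu [3]:

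- $O(m^3n^7)=O(n^{13})$ for finding a shortest odd hole;
- $O(mn^5)$ for detecting an odd hole, and hence $O(n^7)$ for recognizing perfect graphs.

Let $\omega(1,1,5)$ be the exponent of multiplying an $n\times n$ matrix by an $n\times n^5$ matrix. Le Gall and Urrutia [7] proved $\omega(1,1,5)\le 6.157233$.

**Theorem 1.** *There are deterministic algorithms that find a shortest odd hole of $G$, or report that there is none,*

*(a) in $O(m^2n^3)=O(n^7)$ time, without fast matrix multiplication;*

*(b) in $O(n^{\omega(1,1,5)+1/2+\varepsilon})$ time for every $\varepsilon>0$, and in particular in $O(n^{6.66})$ time.*

A graph is perfect if and only if neither it nor its complement has an odd hole [6]. So **perfect graphs can be recognized in $O(n^{6.66})$ time**. Any better bound on $\omega(1,1,5)$ can be substituted in (b); see [9] for recent work on rectangular exponents, which we do not use.

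**Method and credit.** We minimize one quantity, the weight of a *bypass*, over all shortest odd holes. Bypasses generalize both the major vertices with a longest gap of [2] and the great pyramids of [1]. In every case, five guessed vertices and a constant number of searches then recover a shortest odd hole.

Lemma 5 is a single-vertex counterpart of the heavy-edge theorem of [2]. Its parity count follows ideas used for normal sets in [5] and for the Roussel–Rubio lemma (see [12]). Section 8 batches many searches by matrix multiplication. Connected components of many induced subgraphs are batched in [8], and a similar split by degrees is used for streaming breadth-first search [13]. We assume no structural theorem from these papers.

**Notation.** We identify subgraphs with their vertex sets, and write $u\sim v$ for adjacency. A path or walk $P$ has length $|P|$ and interior $P^*$. The set $N[X]$ consists of $X$ and all its neighbours. Two sets are *anticomplete* if they are disjoint and no edge joins them. A vertex or edge is *complete* to a set if the vertex, or each end of the edge, is adjacent to all its members. A *$U$-path* is a path whose interior lies in $U$. A shortest $U$-path between two vertices is induced.

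## 2. The algorithm

For a path $D$ with ends $d_1,d_2$, put
$$W(D)=V\setminus\bigl(N[D^*]\cup(N(d_1)\cap N(d_2))\bigr).$$

**Complete$(D)$.** For $v\in W(D)$, let $\delta_i(v)$ be the length of a shortest $W(D)$-path from $d_i$ to $v$. Let $U=\{v\in W(D):\delta_1(v)\ne\delta_2(v)\}$. Return the union of $D$ and a shortest $U$-path from $d_1$ to $d_2$.

We run the following trials for all choices of the listed vertices, with repetitions allowed. A trial is abandoned if an object it needs does not exist.

**A.** For $(v_1,\dots,v_5)$ with $v_1\sim v_2$, return $v_1\cdots v_5v_1$.

**B.** For an induced path $d_1zd_2$, return Complete$(d_1zd_2)$.

**C.** For a path $d_1s_1s_2d_2$ and a vertex $x$, return the union of this path and a shortest $(V\setminus N[\{s_1,s_2,x\}])$-path from $d_1$ to $d_2$.

**D.** For $(x,d_1,d_2,z,w)$ with $x\sim d_1$, try both
$$U=V\setminus N[\{x,w\}]\qquad\text{and}\qquad U=(V\setminus N[\{x,d_1\}])\cup\{w\}.$$
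Let $D$ be the union of shortest $U$-paths from $z$ to $d_1$ and from $z$ to $d_2$. If $D$ is a path, return Complete$(D)$.

**E.** For a triangle $b_1b_2b_3$ and vertices $a,z$, do the following.

1. Put $U_1=V\setminus N[\{b_1,b_3\}]$. Let $Q_b$ be a shortest $(U_1\setminus N[a])$-path from $z$ to $b_2$. Let $Q_a$ be a shortest $(U_1\setminus N[Q_b-z])$-path from $z$ to $a$. Put $P_2=Q_a\cup Q_b$.
2. If $a\sim b_3$, let $P_3$ be the edge $ab_3$. Otherwise put
$$U_2=V\setminus\bigl(N[P_2-a]\cup(N(b_1)\cap N(b_3))\bigr).$$
For $v\in U_2\cap N(a)$ and $i\in\{1,3\}$, let $\lambda_i(v)$ be the length of a shortest $(U_2\setminus N(a))$-path from $b_i$ to $v$, or $\infty$ if there is none. Among the vertices with $\lambda_3(v)<\lambda_1(v)$, choose one minimizing $\lambda_3(v)$. Let $P_3$ be its path from $b_3$, followed by the edge $va$.
3. Let $P_1$ be a shortest $(V\setminus N[(P_2\cup P_3)-a])$-path from $a$ to $b_1$. Return $P_1\cup P_2$ together with the edge $b_1b_2$.

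We discard every returned object that is not an odd hole, and output a shortest remaining one. If none remains, we report that $G$ has no odd hole.

It suffices to show that, if $G$ has an odd hole, some trial returns a shortest one. Let $L$ be the length of a shortest odd hole. Trial A handles $L=5$, so assume $L\ge7$. We constantly use the fact that **every hole of length less than $L$ is even**.

## 3. Bypasses

Let $C=B\cup D$ be a shortest odd hole, divided into two paths with the same ends, where $|D|\ge2$. A *bypass* of $B$ is an induced path $R$ with these ends such that $|R|<|B|$ and $R^*$ is anticomplete to $D^*$. Its *weight* is $|B|+|R|$. Since $R\cup D$ is a hole shorter than $C$, every weight is odd.

A walk between the ends of $B$ that is shorter than $B$, and whose interior is anticomplete to $D^*$, contains a bypass. We use this without further comment.

Let $\Phi$ be the minimum weight over all choices of $C,B,R$, with $\Phi=\infty$ if there is no bypass. A bypass is *optimal* if it has weight $\Phi$ and, subject to this, $|R|$ is minimum. Let $\rho$ be this minimum length.

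**Lemma 2 (rerouting).** *Let $C=B\cup D$ be as above, with $B=s_0\cdots s_\beta$ and $\beta+2\le\Phi$. Let $Q$ be a walk of length $t$ from $s_j$ to $s_v$, with interior in $W(D)$. Suppose that*
$$t\le|v-j|\qquad\text{and}\qquad t+\max(j,\beta-j)\le\Phi-2.$$
*Then $t=|v-j|$, and substituting $Q$ for the subpath of $B$ between $s_j$ and $s_v$ gives a shortest odd hole.*

*Proof.* We use induction on $t$, over all choices of $B$. We may assume $t\ge2$ and $v>j$. Write $Q=q_0\cdots q_t$. By induction, for $1\le i\le t-2$, every neighbour of $q_i$ in $B$ has index within $i+1$ of $j$.

Let $u$ and $v'$ be the least and greatest indices of neighbours of $Q^*$ in $B$. As $v'\ge v\ge j+t$, we have $q_{t-1}\sim s_{v'}$. Choose $q_i\in Q^*$ adjacent to $s_u$. The walk $s_uq_i\cdots q_{t-1}s_{v'}$ has length
$$t-i+1\le t\le v-j\le v'-u,$$
and its interior is anticomplete to $C\setminus\{s_u,\dots,s_{v'}\}$. If it is an induced path of length $v'-u$, then it equals $Q$ and we are done. Otherwise it contains a bypass, so
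$$\Phi\le(v'-u)+(t-i+1).$$

If $i=t-1$, this forces $u=0$ and $v'=\beta$, contrary to $q_{t-1}\in W(D)$. Thus $u\ge j-i-1$, and $\Phi\le\beta-j+t+2\le\Phi$. Hence $u=j-i-1$ and $v'=\beta$.

By induction we may substitute $q_0\cdots q_is_u$ into $B$, after which $q_i$ has index $j-i$. The walk $q_i\cdots q_{t-1}s_\beta$ satisfies the hypotheses for this new path. Its length is $t-i<\beta-(j-i)$, contradicting the induction hypothesis. ∎

**Lemma 3.** *Let $C=B\cup D$ be a shortest odd hole with $|D|\ge2$, with $|B|\ge3$ odd, and with $|B|+2\le\Phi$. Then* Complete$(D)$ *returns a shortest odd hole.*

*Proof.* Write $B=s_0\cdots s_{2k+1}$, where $s_0=d_1$. Lemma 2 gives $\delta_2(s_k)\ge k+1$. Hence $\delta_2(s_i)\ge i+1>\delta_1(s_i)$ for $1\le i\le k$. By this and symmetry, $B^*\subseteq U$. So the $U$-path $P$ found by the procedure has $|P|\le|B|$.

The first interior vertex of $P$ has $\delta_1<\delta_2$, and the last has $\delta_2<\delta_1$. So $P$ has consecutive vertices $u,v$ with these respective properties. Then
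$$\delta_1(u)\le\delta_2(u)-1\le\delta_2(v)\le\delta_1(v)-1\le\delta_1(u),$$
and so $|P|\ge2\delta_1(u)+1$.

Every interior vertex of a shortest $W(D)$-path from $d_1$ to $u$ also has $\delta_1<\delta_2$, and symmetrically for $d_2$ and $v$. These are therefore $U$-paths, and $|P|=2\delta_1(u)+1$. Thus $P\cup D$ is an odd hole of length at most $L$. ∎

If $\Phi\ge L$, Lemma 3 shows that trial B succeeds. **Assume from now on that $\Phi<L$.** Fix an optimal bypass $R=r_0\cdots r_\rho$ of $B=s_0\cdots s_\beta$ in $C=B\cup D$, with $r_0=s_0$.

**Lemma 4.** *If $\rho\ge3$, then for every optimal bypass the sets $R^*$ and $B^*$ are disjoint, and exactly one edge joins them. This edge is $r_1s_1$ or $r_{\rho-1}s_{\beta-1}$.*

*Proof.* Suppose $r_i\sim s_j$, where $1\le i\le\rho-2$ and $j\ge i+1$. Choose $i$ minimum and then $j$ maximum. The interior of $r_0\cdots r_is_j$ is anticomplete to $C\setminus\{s_0,\dots,s_j\}$. Since $j+i+1<\Phi$, this walk contains no bypass. So it is an induced path of length $j=i+1$. Substituting it into $C$ gives a shortest odd hole in which $r_i\cdots r_\rho$ is a bypass of weight $\Phi-2i$, a contradiction.

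So $r_i\sim s_j$ implies $j\le i$ when $1\le i\le\rho-2$. Symmetrically, it implies $j\ge i+\beta-\rho>i$ when $2\le i\le\rho-1$. Hence $R^*\cap B^*=\emptyset$, and only the two stated edges are possible. If neither is present, there is an odd hole of length $\Phi$. If both are present, there is one of length $\Phi-2$. ∎

Suppose $\rho=2$, and put $x=r_1$. Then $\beta$ is odd, and there are three cases.

- If $\beta=3$, trial C finds a path of length at most $|D|$. With $x$ it forms a hole shorter than $L$, so its length is even. Hence trial C succeeds.
- If $x$ has a neighbour among $s_2,\dots,s_{\beta-2}$, Section 4 shows that trial D succeeds.
- Otherwise $\beta\ge5$, and $x$ is adjacent to exactly one of $s_1,s_{\beta-1}$, since there is no odd hole of length $\beta$ or $\beta+2$. So the conclusion of Lemma 4 holds here too.

Sections 5–7 show that trial E succeeds whenever the conclusion of Lemma 4 holds.

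## 4. Trial D

In this section $R=d_1xd_2$, where $d_1=s_0$ and $d_2=s_\beta$. The vertex $x$ has a neighbour in $M=\{s_2,\dots,s_{\beta-2}\}$, and $\beta\ge5$ is odd. Write $|D|=2r$. Since $\Phi<L=\beta+2r$, we have $r\ge2$. Let $z$ be the middle vertex of $D$, and let $e_i$ be the neighbour of $d_i$ in $D$.

Put $V_0=V\setminus N[B^*\cup\{x\}]$. An induced $V_0$-path from $d_1$ to $d_2$ of length at most $2r$ forms a hole with $x$, so its length is even. It therefore forms an odd hole with $B$. Consequently:

> $(*)$ Every walk from $d_1$ to $d_2$ of length at most $2r$ with interior in $V_0$ is an induced path of length $2r$, and forms a shortest odd hole with $B$.

Let $F$ be the set of vertices at distance at most $r-2$ from $z$ in $G[V_0]$. By $(*)$, $F$ is anticomplete to $B\cup\{x\}$. Let $Y$ be the set of vertices outside $N[x]$ that have a neighbour in $F$ and a neighbour in $B^*$. Note that $Y\cap B=\emptyset$.

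**Lemma 5.** *Some vertex of $B$ is complete to $Y$.*

*Proof.* For nonadjacent $u,v\in Y\cup\{x\}$, a *$uv$-link* is an induced path between them with interior in $B$. Consecutive neighbours in $B$ of a member of $Y\cup\{x\}$ are adjacent or at even distance, since $\beta+2<L$. We call this the *gap rule*. Because $x$ has a neighbour in $M$, no $xy$-link meets both $\{s_0,s_1\}$ and $\{s_{\beta-1},s_\beta\}$.

**(1)** *Let $s_i$ and $s_j$ be the first and last neighbours of $y\in Y$ in $B$. Every $xy$-link avoiding $s_0,s_1$ has the parity of $i$. Every $xy$-link avoiding $s_{\beta-1},s_\beta$ has the parity of $\beta-j$.*

Let $T$ be a shortest $(F\cup\{e_1\})$-path from $y$ to $d_1$, so $|T|\le2r-1$. Then $|T|\equiv i+1\pmod 2$. Indeed, either $i=0$ and $|T|=1$, or $T\cup\{s_0,\dots,s_i\}$ induces a hole shorter than $L$.

A link $P$ avoiding $s_0,s_1$ has length at most $\beta-1$, since $x$ has two neighbours among $s_2,\dots,s_\beta$. So $P\cup T$ induces a hole of length $|P|+|T|+1<L$, giving $|P|\equiv i$. The other assertion is symmetric.

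Call $y$ *regular* if $i$ is even, $j$ is odd, and all $xy$-links are even.

**(2)** *If $y$ is not regular, then it has exactly one neighbour in $B$. This neighbour is $s_1$ or $s_{\beta-1}$, and is adjacent to $x$.*

Suppose first that $y$ has a neighbour in $M$. Then some $xy$-link has interior in $M$. By (1), all $xy$-links have the parity of both $i$ and $\beta-j$.

Suppose this parity is odd, so that $x,y$ have no common neighbour in $B$. Cut $B$ at all neighbours of $x$ and of $y$. The pieces joining a neighbour of $x$ to a neighbour of $y$ are odd, and their number is even. The other odd pieces are the edges complete to $x$ and the edges complete to $y$. By the gap rule there is an odd number of each kind, as $\beta$ and $j-i$ are odd. So $\beta$ is even, a contradiction. Thus $y$ is regular.

Now suppose $y$ has no neighbour in $M$. By the gap rule and symmetry, assume $y\sim s_1$ and $y\not\sim s_{\beta-1}$. Then $j\in\{1,\beta\}$ is odd. Let $s_g$ be the first neighbour of $x$ with $g\ge1$. By (1) the link $ys_1\cdots s_gx$ is even, so $g$ is odd, and the gap rule gives $g=1$. If $y\sim s_0$, then $y$ is regular by (1). Otherwise $i=1$, and (1) excludes the link $xs_\beta y$. This proves (2).

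**(3)** *Let $S$ be a stable set of regular vertices such that all links between its members are even. Then some edge of $B$ is complete to $S\cup\{x\}$.*

Let $E_v$ be the set of edges of $B$ complete to $v$. For nonempty $S'\subseteq S\cup\{x\}$, list the vertices of $B$ that have a neighbour in $S'$. The first has even index and the last has odd index. Links are even, so by the gap rule two consecutive listed vertices are at odd distance exactly when they form an edge of $\bigcup_{v\in S'}E_v$. Hence each such union has odd size. There is an odd number of sets $S'$, so inclusion–exclusion shows that $\bigcap_{v\in S\cup\{x\}}E_v$ has odd size. This proves (3).

For nonadjacent $y,y'\in Y$, let $T_{yy'}$ be a shortest $F$-path between them. It has length at most $2r-2$. It forms a hole shorter than $L$ with any $yy'$-link, since such a link has length at most $\beta+1$. It also does so with any induced path $ycxc'y'$ where $c,c'\in B$. Thus:

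**(4)** *If there is such a path $ycxc'y'$, or if $y,y'$ have a common neighbour in $B$, then all $yy'$-links are even.*

Suppose some $y$ is not regular, say with unique neighbour $s_1$. We show that $s_1$ is complete to $Y$. Let $y'\in Y$ be nonadjacent to $s_1$. By (2), or by (3) with $S=\{y'\}$, the vertices $x,y'$ have a common neighbour $c\in B$ of index at least $3$. As there is no 5-hole, $y\not\sim y'$. The path $ys_1xcy'$ and (4) show that all $yy'$-links are even. But the first neighbour $s_g$ of $y'$ with $g\ge2$ has $g$ even, by (2) and the gap rule. So $ys_1\cdots s_gy'$ is an odd link, a contradiction.

We may therefore assume that all members of $Y$ are regular. By (3), for each $y$ some edge of $B$ is complete to $\{x,y\}$. Two such edges either meet or contain two nonadjacent vertices, one from each. So by (4), all links are even.

Suppose the lemma fails. Take a minimal $Y'\subseteq Y$ such that no vertex of $N(x)\cap B$ is complete to $Y'$. For each $y\in Y'$, choose $w_y\in N(x)\cap B$ complete to $Y'-y$; then $w_y\not\sim y$. If $y\sim y'$, the 5-cycle $xw_yy'yw_{y'}x$ needs a chord, so $w_y\sim w_{y'}$. Hence $G[Y']$ is bipartite.

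Choose a bipartition $(S,S')$ of $G[Y']$ with all isolated vertices in $S$. By (3), some edge $st$ of $B$ is complete to $S\cup\{x\}$. Let $y\in S'$, and let $v\in S$ be a neighbour of $y$. If $y\not\sim s$, the 5-cycle $xsvyw_vx$ forces $s\sim w_v$, and likewise for $t$. Since $B$ has no triangle, $y$ is adjacent to $s$ or $t$.

Neither $s$ nor $t$ is complete to $Y'$. So there are $y,y'\in S'$ with $y\not\sim s$ and $y'\not\sim t$. Then $ytsy'$ is an odd link, a contradiction. ∎

If the vertex given by Lemma 5 lies in $B^*$, take it as $w$ and use the first set $U$ of trial D. Otherwise we may assume it is $d_1$; take $w=e_1$ and use the second set. In both cases
$$D^*\subseteq U\subseteq V\setminus(N[x]\cup Y).$$
The two paths found from $z$ have length at most $r$. Their interiors lie in $V_0$, since the first interior vertex outside $V_0$ would belong to $Y$. By $(*)$ and Lemma 3, trial D returns a shortest odd hole.

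## 5. Optimal pyramids

A *pyramid* consists of an *apex*, a *base* triangle, and three induced paths, the *legs*, from the apex to the three base vertices. The legs share only the apex, at most one has length one, and the only edges between them away from the apex are those of the base. Two legs have the same parity, and these induce an odd hole.

Assume that the conclusion of Lemma 4 holds, say with the edge $r_1s_1$. Then $C\cup R$ induces a pyramid with apex $a=s_\beta$, base $(b_1,b_2,b_3)=(s_0,s_1,r_1)$, and legs
$$P_1=D,\qquad P_2=B-b_1,\qquad P_3=R-b_1.$$
Put $\ell_i=|P_i|$ and $\sigma=\ell_2+\ell_3$. Since $\Phi\le L-2$, we have
$$L=\ell_1+\ell_2+1,\quad \Phi=\sigma+2,\quad \rho=\ell_3+1,\quad \ell_2>\ell_3,\quad \ell_2\ge3,\quad \ell_1\ge\ell_3+3.$$

Call any pyramid with these leg lengths *optimal*; each one gives an optimal bypass. Write $P_1=y_0\cdots y_{\ell_1}$ and $P_2=x_0\cdots x_{\ell_2}$, where $x_0=y_0=a$. Let $Z$ be the path $P_3\cup P_2$ from $b_3$ to $b_2$, of length $\sigma$.

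We use four facts.

**(F1)** *In every pyramid, some two legs have total length at least $\ell_1+\ell_2$.*

**(F2)** *Every walk from $a$ to $b_1$ with interior anticomplete to $Z-a$ has length at least $\ell_1$.*

**(F3)** *No bypass of a path longer than $\ell_2+1$ has weight at most $\Phi+1$.*

**(F4)** *For $c\ge1$, no pyramid has legs of lengths at most $\ell_1-c+1$, $\ell_2+c$ and $\ell_3-c$ respectively.*

Fact (F1) follows from the definition of $L$. For (F2), apply (F1) to the pyramid formed by $P_2$, $P_3$ and an induced path within the walk. In (F3) the weight is odd, hence equal to $\Phi$, and the bypass would be shorter than $\rho$. In (F4), the odd hole of the pyramid must use the first two legs, and it has length $L$ by parity. The third leg and a base edge then form a bypass of weight at most $\Phi$ and length less than $\rho$, which is impossible.

Put $h=\lceil\ell_2/2\rceil$ and $k=\lfloor\ell_2/2\rfloor$. Consider trial E with $a,b_1,b_2,b_3$ and $z=x_h$. Lemmas 6 and 7 show that steps 1 and 2 find the legs $P_2,P_3$ of an optimal pyramid. Step 3 then finds a path of length exactly $\ell_1$, by (F2), and returns a shortest odd hole.

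## 6. The leg $P_2$

**Lemma 6.** *Replacing $P_2$ by $Q_a\cup Q_b$ gives an optimal pyramid.*

*Proof.* Apply Lemma 2 with $D=P_1$ and $B=x_0\cdots x_{\ell_2}b_1$. For walks starting at $z$, its second length condition says that the length is at most $h+\ell_3-1$. We obtain:

> **(S)** Let a walk from $z$ to $x_j$ have length at most $\min(h,|j-h|)$ and interior anticomplete to $(P_1-a)\cup\{b_3\}$. Substituting it into $P_2$ gives an optimal pyramid.

Indeed, Lemma 2 gives a shortest odd hole in which $R$ is still an optimal bypass. If $P_3^*\ne\emptyset$, Lemma 4 shows that $P_3^*$ is anticomplete to the new $P_2-a$.

We first treat $Q=Q_b$, putting $T=k$. We then treat $Q=Q_a$, putting $T=h$ and considering only choices of $P_2$ that contain $Q_b$. In each case $Q$ exists and $|Q|\le T$. By (S), it suffices to show that $Q^*$ is anticomplete to $P_1-a$.

Suppose not. Write $Q=q_0q_1\cdots$ with $q_0=z$. Let $q=q_t$ be its first interior vertex with a neighbour in $P_1-a$. Then $q\notin P_1\cup Z$ and $t\le T-1$. If $t=T-1$, then $q$ is adjacent to the last vertex of $Q$. Let $y_p$ be the neighbour of $q$ in $P_1$ with $p$ maximum, so $1\le p<\ell_1$.

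Choose $P_2$, with $x_h=z$, to contain as long an initial segment $q_0\cdots q_c$ of $Q$ as possible. Then $c<t$ and $q_c=x_{h\pm c}$. The *level* of a vertex of $Z$ is its distance from $a$ along $Z$. Its *depth* is its distance along $Z$ from the nearer of $b_2,b_3$.

**(1)** *Let $c<i<t$. Every neighbour $x_j$ of $q_i$ has $|j-h|\le i$. Every neighbour of $q_i$ in $Z$ has level at least $h-i$ and depth at least $k-i$.*

The first assertion follows from (S) and the choice of $c$. It implies the second for neighbours in $P_2$.

Let $\zeta\in P_3^*$ be a neighbour of $q_i$, so $\ell_3\ge2$. If its level is too small, then $q_0\cdots q_i\zeta$ extends along $P_3$ to a walk to $a$ of length at most $h$. If its depth is too small, it extends through $b_3$ to a walk to $b_1$ of length at most $k+1$. In either case Lemma 2 substitutes the walk into $B$. Then $\zeta\in B^*\cap R^*$, contrary to Lemma 4.

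**(2)** *The vertex $q$ has no neighbour $x_j$ with $j>h+t$.*

Suppose it has one, with $j$ maximum. Then $Q=Q_b$, so $q\not\sim a$. The path $y_pqx_j$ is a bypass of weight $p+j+2$. Hence
$$p\ge\ell_3+(\ell_2-j),\qquad\text{with equality only if }\ell_3=1.$$
The connected set $A=\{q_0,\dots,q_{t-1},x_1,\dots,x_h\}$ is anticomplete to $\{x_j,\dots,x_{\ell_2}\}$, by (1).

If $p=1$, then $\ell_3=1$ and $x_j=b_2$. A shortest $A$-path from $q$ to $a$ has length at most $t+h<\ell_2$. It forms holes with both $qy_1a$ and $qb_2b_3a$. One of these is odd and shorter than $L$, which is impossible.

So $p\ge2$. There is a pyramid with apex $q$ whose legs are $qy_p\cdots b_1$, $qx_j\cdots b_2$, and a shortest $(A\cup P_3)$-path from $q$ to $b_3$. Their lengths are $\ell_1-p+1$, $\ell_2-j+1$, and at most $t+h+\ell_3\le j-1+\ell_3$. Only the first and third can satisfy (F1), which gives $p\le\ell_3-(\ell_2-j)$. Equality therefore holds above, and $p=\ell_3=1$, a contradiction.

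**(3)** *$p\ge\ell_3+T-t$. In particular, $p\ge\ell_3+1\ge2$.*

Choose an edge $q_ix_j$ with $c<i\le t$ and $j$ maximum. Then $j\ge h-c$. The walk $x_jq_i\cdots q_ty_p$ has length $t-i+2\le h-c<j+p$. So it contains a bypass of the path from $x_j$ to $y_p$ through $a$, and
$$p+j+t-i+2\ge\Phi.$$
For $Q_b$, (1) and (2) give $j-i\le h$. For $Q_a$ we have $j\le h$, so $j-i\le k$. In both cases $j-i\le\ell_2-T$, and (3) follows.

From now on, let $q_i$ be the last of $q_{c+1},\dots,q_t$ with a neighbour in $Z$. Put $K=N(q_i)\cap Z$ and $\tau=t-i+1$. The vertices $q_i,\dots,q_t$ are not in $Z$. By (1), (2) and the definition of $Q$, the set $K$ contains neither $b_2$ nor $b_3$.

**(4)** *Either $K=\{a\}$, or $K$ consists of two adjacent vertices.*

Every member of $K$ has depth at least $\tau$. This is clear if $i=t$. If $i<t$, then $t\le T-2\le k-1$, and it follows from (1).

If $K$ has two nonadjacent vertices, then $Z$ and the path $q_i\cdots q_ty_p\cdots b_1$ contain a pyramid with apex $q_i$. One leg has length $\ell_1-p+\tau$. The other two have length at most $\sigma-\tau-1$ each, and at most $\sigma$ in total. So (F1) gives $p\le\ell_3-1$, contrary to (3).

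If $K$ is a single vertex, it is the apex of a similar pyramid. One leg has length $\ell_1-p+\tau+1$, and the other two have length at most $\sigma-\tau$ each, and $\sigma$ in total. So $p\le\ell_3+1$. By (3), $t=T-1$, and hence $K=\{a\}$. This proves (4).

**(5)** *Some member of $K$ has level less than $h-i$.*

Suppose not. Then $K$ is an edge and $t\le T-2$. Let $y_{p'}$ be the neighbour of $q$ in $P_1$ with $p'$ minimum, so $p'\ge1$.

The hole induced on $Z$ and the path $y_0\cdots y_{p'}q_t\cdots q_i$ form a pyramid with apex $a$ and base $K\cup\{q_i\}$. One leg has length $p'+\tau$. The other two have total length $\sigma$. Each of them has length at most $\sigma-(h-i)$, by our supposition, (1) and (2). So (F1) gives
$$\ell_1-p'\le\ell_3+t+1-h\le\ell_3-1.$$

Choose an edge $q_gx_j$ with $c<g\le t$ and $j$ minimum. Then $h-g\le j\le h+c$. The walk $x_jq_g\cdots q_ty_{p'}$ has length $t-g+2\le k-c\le\ell_2-j$. So it contains a bypass of the path from $x_j$ to $y_{p'}$ through $b_2b_1$. Its weight is at most
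$$(\ell_2-j+1+\ell_1-p')+(t-g+2)\le\sigma+2+t-h<\Phi,$$
a contradiction. This proves (5).

**Conclusion.** By (1) and (5), $i=t$. Put $d=h-t\ge1$. All members of $K$ have level at most $d$, and one has level less than $d$.

As $q_c$ has level at least $h-c>d$, it is not adjacent to $q$, so $t\ge c+2$. Let $q_g$ be the last of $q_{c+1},\dots,q_{t-1}$ with a neighbour in $Z$, and put $K'=N(q_g)\cap Z$. By (1), all members of $K'$ have level at least $h-g\ge d+1$. Also $q_g\notin Z$: otherwise $g=t-1$ and $q_g\in K\setminus\{a\}$, so $q_g$ would have a neighbour of level less than $d$.

Suppose $K'$ meets both $P_2$ and $P_3$. Then there is a pyramid with apex $q_g$ and base $b_1b_2b_3$. Its leg $q_g\cdots q_ty_p\cdots b_1$ has length $t-g+1+\ell_1-p$. For $j=2,3$, its leg to $b_j$ has length at most $1+\ell_j-(h-g)$. Since $p+d\ge3$, this contradicts (F1).

So $K'\subseteq P_j$, where $\{j,j'\}=\{2,3\}$. There is a pyramid with apex $q$ and these legs:

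- $qy_p\cdots b_1$, of length $\ell_1-p+1<\ell_1$;
- the path along $Q$ to $q_g$, then to the member of $K'$ nearest $b_j$, then along $P_j$ to $b_j$, of length at most $\ell_j+1-d$;
- the path to the member of $K$ nearest $b_{j'}$, then along $Z$ to $b_{j'}$, of length at most $\ell_{j'}+d$.

The second leg has total length less than $\ell_1+\ell_2$ with either of the others. By (3), $p\ge\ell_3+d-1$, so the first and third legs total at most $\ell_1+2+\ell_{j'}-\ell_3$. If $j'=3$, this is less than $\ell_1+\ell_2$ because $\ell_2\ge3$. If $j'=2$, then $K'\subseteq P_3^*$ has a vertex of level at least $2$, so $\ell_3\ge3$ and the same holds. This contradicts (F1). ∎

## 7. The leg $P_3$

Fix an optimal pyramid with $P_2=Q_a\cup Q_b$.

**Lemma 7.** *Replacing $P_3$ by the path found in step 2 gives an optimal pyramid.*

*Proof.* We may assume $\ell_3\ge2$. Recall that $R=r_0\cdots r_\rho$, where $r_0=b_1$, $r_1=b_3$ and $r_\rho=a$. A *jump* is a triple $(F,u,v)$, where $F=f_1\cdots f_s$ is a path in $G[U_2]$ with $s\ge1$, such that

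- $f_1\sim r_u$, $f_s\sim r_v$ and $u+s+1\le v$;
- $f_1,\dots,f_{s-1}$ are nonadjacent to $a$;
- if $f_s\sim a$, then $\lambda_1(f_s)\ge s+\max(u,1)$.

**Claim.** *For every jump, $F$ is anticomplete to $P_1-a$.*

If a jump satisfies the claim, then $u\ge1$. The walk $r_0\cdots r_uFr_v\cdots r_\rho$ has length at most $\rho$ and contains a bypass of $B$. By minimality of $\Phi$, it is an induced path of length $\rho$. So $v=u+s+1$, and we can *splice* $F$ into $P_3$. This gives an optimal pyramid with the same $P_1,P_2$, in which $f_i$ is the new $r_{u+i}$.

The claim implies the lemma. There is no jump with $u=0$, so $\lambda_1(r_{\rho-1})\ge\rho$, while $\lambda_3(r_{\rho-1})\le\rho-2$. Step 2 therefore finds a path $b_3f_1\cdots f_sa$ with $s\le\rho-2$ and $\lambda_1(f_s)\ge s+1$. Then $(f_1\cdots f_s,1,\rho)$ is a jump, and we splice it.

To prove the claim, take a counterexample with $s$ minimum, over all choices of $P_3$. Then take $u$ minimum and $v$ maximum. Every shorter jump can be spliced, and so has equality in the first condition. In particular, $F$ is induced.

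**(1)** *If $s\ge2$, then the neighbours of $f_1$ in $R$ lie in $\{r_u,r_{u+1}\}$, those of $f_s$ lie in $\{r_{u+s},\dots,r_v\}$, and $F^*$ is anticomplete to $R$.*

Suppose $f_i\sim r_j$ with $i<s$ and $j\ge u+i+1$. Splice the shorter jump $(f_1\cdots f_i,u,j)$. Then $(f_{i+1}\cdots f_s,u+i,v)$ is a shorter jump for the new pyramid. Both parts of $F$ are anticomplete to $P_1-a$, a contradiction.

Suppose $f_i\sim r_j$ with $i>1$ and $j\le u+i-1$. Splice $(f_i\cdots f_s,j,v)$, which forces $j=u+i-1$. Then $(f_1\cdots f_{i-1},u,u+i)$ is a shorter jump, giving the same contradiction.

It remains to exclude $f_i\sim r_{u+i}$ with $1<i<s$. Take the least such $i$. If $u\ge1$, then $r_1\cdots r_uf_1\cdots f_ir_{u+i}\cdots r_\rho$ and $P_2$ induce a hole of length $\Phi$. If $u=0$, then $f_1\not\sim r_1$ by the definition of $U_2$, and $r_0f_1\cdots f_ir_i\cdots r_0$ is a hole of length $2i+1$. Both holes are odd and shorter than $L$. This proves (1).

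It follows that $F\cap R=\emptyset$. For $s=1$, this holds because $R\cap U_2=P_3^*$ is anticomplete to $P_1-a$.

**(2)** *Let $H$ be an induced path from $b_1$ to $f_s$ with interior anticomplete to $Z$, such that $|H|+1+\rho-v<\ell_1$. Then $N(f_s)\cap Z=\{r_{v-1},r_v\}$.*

Otherwise $f_s$ has exactly one neighbour in $Z$, or two nonadjacent ones. In the first case $H\cup Z$ is a pyramid with apex $r_v$ and leg lengths $|H|+1$, $\ell_2+\rho-v$ and $v-1$. In the second it contains a pyramid with apex $f_s$ and leg lengths $|H|$, $\ell_2+\rho-v+1$ and at most $v-2$. Both contradict (F1).

**(3)** *If $u=0$, then $f_s\not\sim a$, $N(f_s)\cap Z=\{r_{v-1},r_v\}$, and $v\ge s+2$.*

If $f_s\sim a$, then $\lambda_1(f_s)\le s$, contrary to the definition of a jump. The second assertion is (2) with $H=b_1F$. Finally, the hole $r_0Fr_{v-1}\cdots r_0$ has length $s+v<L$, so $v\ne s+1$.

**(4)** *If $u\ge1$, then $F-f_s$ has a neighbour in $P_1-a$, $N(f_s)\cap Z=\{r_{v-1},r_v\}$, and $f_1\sim r_{u+1}$.*

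Let $p$ be maximum such that $y_p$ has a neighbour in $F$, so $1\le p<\ell_1$. Let $f_i$ and $f_{i'}$ be its first and last neighbours in $F$. We claim that
$$p+u+i\ge\ell_3+2.$$
Otherwise $p<\ell_3$, and $r_0\cdots r_uf_1\cdots f_iy_p$ is a bypass of the path from $b_1$ through $P_2$ to $y_p$. Its weight is $\ell_2+2+p+u+i\le\Phi+1$, contrary to (F3). Since $u+i\le\ell_3$, it also follows that $p\ge2$.

If $i=i'$, then $f_i$ is the apex of a pyramid with legs
$$f_iy_p\cdots b_1,\qquad f_i\cdots f_sr_v\cdots r_\rho x_1\cdots b_2,\qquad f_i\cdots f_1r_u\cdots r_1.$$
This contradicts (F4) with $c=\rho-u-i$. So $i<i'$, which gives the first assertion.

Now $H=b_1\cdots y_pf_{i'}\cdots f_s$ satisfies
$$|H|+1+\rho-v\le\ell_1+\rho+1-(p+u+i')<\ell_1,$$
so (2) gives the second assertion.

The path $r_1\cdots r_uFr_v\cdots r_\rho$ and $P_2$ induce a hole of length $\Phi+u+s-v<L$. Hence $v-u-s$ is odd. If $f_1\not\sim r_{u+1}$, then $r_uFr_{v-1}\cdots r_u$ is an odd hole of length $s+v-u<L$. This proves (4).

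**(5)** *Suppose $u\ge1$. Let $p\ge1$ be minimum such that $y_p$ has a neighbour in $F-f_s$, and let $f_i$ be its first neighbour. Then $\ell_1-p\le u+i-2$. Moreover, $f_s\not\sim a$.*

The hole induced on $Z$ and the path $y_0\cdots y_pf_i\cdots f_1$ form a pyramid with apex $a$ and base $f_1r_ur_{u+1}$. Its legs have lengths $p+i$, $\ell_2+u$ and $\ell_3-u$. So (F4) gives the inequality, and in particular $p\ge2$.

If $f_s\sim a$, the walk $b_1\cdots y_pf_i\cdots f_s$ shows that
$$\lambda_1(f_s)\le(\ell_1-p)+1+(s-i)\le u+s-1,$$
contrary to the definition of a jump. This proves (5).

**Conclusion.** In all cases $F$ is anticomplete to $a$, and $N(f_s)\cap Z=\{r_{v-1},r_v\}$. Let $p\ge1$ now be minimum such that $y_p$ has a neighbour in $F$. Let $f_i$ be its first neighbour, and put $e=\ell_1-p$. We show that
$$e+s-i\le v-1.$$
This is clear if $e=0$, so suppose $e\ge1$.

- If $i<s$ and $u\ge1$, it follows from (5).
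- If $i<s$ and $u=0$, apply (F2) to $y_0\cdots y_pf_i\cdots f_1b_1$. This gives $e\le i+1$, and (3) gives $s+1\le v-1$.
- If $i=s$, there is a pyramid with apex $a$, base $f_sr_{v-1}r_v$, and leg lengths $p+1$, $\ell_2+v-1$ and $\ell_3-(v-1)$. So (F4) gives $e\le v-2$.

In particular $p\ge2$. The walk $y_pf_i\cdots f_sr_v\cdots r_\rho$ has length $s-i+2+\rho-v\le\rho$, and its interior is anticomplete to $\{y_1,\dots,y_{p-1}\}$. So it contains a bypass of the path from $y_p$ through $b_1b_2$ to $a$, which has length $\ell_2+1+e$. The weight is at most $\Phi+1$.

If $e\ge1$, this contradicts (F3). If $e=0$, then $u=0$, so by (3) the walk is shorter than $\rho$ and the weight is less than $\Phi$. This proves the claim and the lemma. ∎

Thus some trial always returns a shortest odd hole, and the algorithm is correct.

## 8. Running time

A *search* takes $s\in V$ and $U\subseteq V$, and computes shortest $U$-paths from $s$ to all vertices, stored as distances and parent pointers. A *query* takes $S\subseteq V$ and computes $|N(v)\cap S|$ for every $v$. Thus a query multiplies the adjacency matrix by a $0/1$ vector.

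One query computes $N[S]$, and one query checks whether a given cycle is induced. So each trial, including the check of its output, needs $O(1)$ searches, $O(1)$ queries and $O(n)$ further time.

Each trial is specified by at most five vertices, two of which are adjacent. There are therefore $O(mn^3)$ trials. A search or query takes $O(m)$ time directly, which proves **Theorem 1(a)**.

For (b), we reduce searches to queries. The notation $\tilde O$ hides polylogarithmic factors.

**Lemma 8.** *A search can be performed deterministically with $\tilde O(\sqrt n)$ queries and $\tilde O(n^{3/2})$ further time.*

*Proof.* Put $U'=U\cup\{s\}$ and $\kappa=\lceil\sqrt n\rceil$. Call a vertex *light* if it has at most $\kappa$ neighbours in $U'$. One query identifies the light vertices.

*Neighbour lists of light vertices.* Identify $V$ with distinct nonzero elements of the field $\mathbb F_{2^b}$, where $n<2^b\le2n$. For $0\le j<2\kappa$, put
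$$\pi_j(v)=\sum_{u\in N(v)\cap U'}u^j.$$
For fixed $j$, each of the $b$ binary coordinates of these sums is obtained, for all $v$ at once, from one query reduced modulo $2$. We have
$$\sum_{j\ge0}\pi_j(v)X^j=\sum_{u\in N(v)\cap U'}\frac1{1-uX}.$$
For light $v$, the right side is a proper rational function whose reduced denominator $\prod_u(1-uX)$ has degree at most $\kappa$. Padé approximation recovers this denominator from the first $2\kappa$ coefficients in $\tilde O(\kappa)$ time [10]. Reversing it gives $\prod_u(X-u)$.

We find its roots by Berlekamp's trace method [11]. For each $\theta$ in a basis of $\mathbb F_{2^b}$ over $\mathbb F_2$, split each current factor $f$ using
$$\gcd\Bigl(f,\ \sum_{i<b}(\theta X)^{2^i}\Bigr),$$
computing the sum modulo $f$ by repeated squaring. The trace form is nondegenerate, so all roots are eventually separated. With fast polynomial arithmetic [10], this takes $\tilde O(\kappa)$ time per vertex.

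*Distances in $G[U']$.* Run breadth-first search from $s$, one layer at a time. Expand a layer using the lists if all its vertices are light, and by one query otherwise. The lists cost $O(n\kappa)$ time in total. If a layer has a vertex that is not light, then it and its two adjacent layers contain more than $\kappa$ vertices. So there are at most $3n/\kappa$ such layers.

*Parents, and vertices outside $U'$.* Sort the reached vertices by distance, and divide them into at most $\kappa$ consecutive blocks of size at most $\kappa$. Query each block. For each $v\ne s$, scan the first block that contains a neighbour of $v$, if there is one. This finds a reached neighbour of minimum distance, which we take as the parent of $v$. The scans take $O(n\kappa)$ time. ∎

Run all $O(n^5)$ trials simultaneously, in $\tilde O(\sqrt n)$ rounds. In each round, every unfinished trial supplies its next query. All these queries are answered together by multiplying the adjacency matrix by an $n\times O(n^5)$ matrix.

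The multiplications take $O(n^{\omega(1,1,5)+1/2+\varepsilon})$ time in total. The remaining work is $\tilde O(n^{6.5})$, which is no larger because $\omega(1,1,5)\ge6$. This proves **Theorem 1(b)**. ∎
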